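# Full Sobolev regularity for elliptic systems on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for self-adjoint elliptic systems of order $2m$ on arbitrary bounded convex domains, and ask when data in $H^{1-m}$ give solutions in $H^{m+1}$. In the plane we prove that this is always so, with a constant independent of the domain. In higher dimensions, for systems with a pointwise positive energy, it holds if and only if all cones obtained by blowing up the domain satisfy Kondratiev's spectral condition. No piecewise smoothness is assumed. The condition is automatic when all normal cones have dimension at most two, and in three dimensions only the vertices have to be examined.

**Contents.** 1 Introduction · 2 Preliminaries · 3 Nearly flat convex boundaries · 4 Convex cones · 5 Decay of the energy near corners · 6 The Dirichlet problem in $H^{m+1}(\Omega)$ · A Two consequences of Calderón's formula

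## 1 Introduction

This paper concerns the Dirichlet problem
$$Lu=f\ \text{ in }\Omega,\qquad u\in H^m_0(\Omega),\tag{1.1}$$
for a self-adjoint elliptic system $L$ of order $2m$ on a bounded convex domain $\Omega\subset\mathbb R^n$, $n\ge2$. We say that (1.1) has *full regularity* if $f\in H^{1-m}(\Omega)$ implies $u\in H^{m+1}(\Omega)$. This is the property behind duality arguments in finite element analysis. Our aim is to decide when it holds, assuming nothing about $\partial\Omega$ except convexity.

Earlier work falls into three groups.

- *Second order equations.* For real scalar equations, full regularity on every convex domain is a theorem of Kadlec [11]. It rests on an integral identity whose boundary term has a sign [10, Chapter 3]. The method extends to systems of special structure, such as the $p$-Laplace system [6]. For general systems the boundary term has no sign.

- *Piecewise smooth domains.* Here Kondratiev's theory [13] reduces the question to the spectra of operator pencils attached to corners and edges [7, 15, 18]. Full regularity on convex polygons follows for the bilaplacian [2], for the Stokes system [12], and for the equations and second order systems of [15, Chapter 8]. These results need a boundary made of finitely many smooth faces.

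- *Derivatives of order $m$ on arbitrary convex domains.* Kozlov and Maz'ya [14] proved that $\nabla^m u$ is bounded for real scalar equations in the plane. Mayboroda and Maz'ya [17] proved the same for the bilaplacian in every dimension. Neither theorem concerns derivatives of order $m+1$.

To our knowledge, full regularity on an arbitrary convex domain has remained open for general systems and for higher order equations, even in the plane. For the Stokes system, whose planar case is equivalent to the bilaplacian, this is recorded in [23]. The difficulty is that the corners of a convex domain may be dense in its boundary. Even the gradient of a $C^1$ convex function need not lie locally in $H^{1/2}$, so one cannot simply flatten the boundary.

We settle the planar problem: *every self-adjoint strongly elliptic system with constant coefficients has full regularity on every bounded convex plane domain, with a constant independent of the domain.* In higher dimensions we treat systems with a pointwise positive energy, and prove that *full regularity holds if and only if every cone arising as a blow-up limit of $\Omega$ satisfies Kondratiev's condition.* This gives full regularity for all such systems whenever the normal cones of $\Omega$ have dimension at most two, for instance if $\Omega$ is $C^1$. For $n=3$ the criterion involves only the tangent cones at the vertices. The precise statement is Theorem 6.1.

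Section 2 introduces the operators and a function $\rho$ that measures the scale at which a corner becomes visible. In Section 3 we show that, where the normal varies little, the terms without sign in the identity of Kadlec and Grisvard can be absorbed. This reduces full regularity to an estimate for $\rho^{-1}\nabla^m u$. Section 4 treats cones by Kondratiev's Mellin transform method, and shows that convex wedges never obstruct regularity. Section 5 passes from cones to all convex domains. It combines a compactness argument in the manner of [1] with Federer's dimension reduction [9], and the role of $\rho$ resembles that of the regularity scale in [5]. The main theorem is proved in Section 6.

#### Notation

Functions take values in $\mathbb C^N$, or in tensors with entries in $\mathbb C^N$. We write $\mathcal S^k$ for the symmetric $k$-tensors, $\langle\cdot,\cdot\rangle$ for the Hermitian product, and $\|\cdot\|_D$ for the norm of $L^2(D)$. The set $D$ is omitted when it is clear. Balls are denoted by $B(x,r)$, with $B_r=B(0,r)$, and $tB$ is the concentric dilate of $B$. Points are written $x=(x',x_n)$, and $\nabla'$, $\Delta'$ act in $x'$.

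A *convex domain* $G$ is a nonempty open convex set, possibly unbounded, and $d_G=\operatorname{dist}(\cdot,\partial G)$. Elements of $H^m_0(G)$ are extended by zero, but derivatives of order $m+1$ are always taken inside $G$. The symbol $\lesssim$ denotes an inequality up to a constant. In Section 3 and Appendix A these constants depend only on $n,m,N$ and the number $\Lambda$ in (2.1).

## 2 Preliminaries

### 2.1 The operators

Let $A:\mathcal S^m\to\mathcal S^m$ be a linear map with
$$A=A^*,\qquad \Lambda^{-1}\le A\le\Lambda .\tag{2.1}$$
We put
$$a(u,\phi)=\int\langle A\nabla^mu,\nabla^m\phi\rangle,\qquad L=(\nabla^m)^*A\nabla^m,\qquad \mathcal D=(\nabla^{m-1})^*.$$
The symbol $L(\xi)$ is defined by $\langle L(\xi)g,h\rangle=\langle A(\xi^{\otimes m}g),\xi^{\otimes m}h\rangle$. It is Hermitian and positive definite for real $\xi\ne0$. Rotations preserve (2.1).

On a bounded domain every $f\in H^{1-m}$ has the form $\mathcal DF$ with $F\in L^2$. By the closed graph theorem, full regularity is therefore equivalent to the estimate
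$$\|\nabla^{m+1}u\|_\Omega\le c\,\|F\|_\Omega\qquad\text{whenever } u\in H^m_0(\Omega),\ Lu=\mathcal DF .\tag{2.2}$$
The best constant $c$ does not change under translations and dilations of $\Omega$.

**Remark 2.1.**

(i) For $n=2$, every homogeneous operator of order $2m$ with a Hermitian positive definite symbol has a representation satisfying (2.1). Indeed, for small $\kappa>0$ the matrix polynomial $L(1,t)-\kappa(1+t^2)^mI$ is nonnegative on $\mathbb R$. By the matrix Fejér–Riesz theorem [22] it equals $M(t)^*M(t)$, where $M$ is a polynomial of degree at most $m$. After homogenization, $M$ defines a map $\tilde M:\mathcal S^m\to\mathbb C^N$, and $A=\tilde M^*\tilde M+\kappa I$ has the given symbol.

(ii) In every dimension, (2.1) covers anisotropic elasticity with a positive definite stiffness tensor. It suffices to add to the energy a small positive multiple of the null Lagrangian $(\operatorname{div}u)^2-\operatorname{tr}((\nabla u)^2)$.

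### 2.2 Convex domains and their blow-ups

Every sequence of convex domains $G_j$ has a subsequence along which $\operatorname{dist}(\cdot,G_j)\to\operatorname{dist}(\cdot,C)$ pointwise, where $C$ is closed, convex and possibly empty. This convergence is metrizable. If $C$ has nonempty interior $G$, we write $G_j\to G$. Each compact subset of $G$ then lies in $G_j$ for large $j$. Otherwise we say that the sequence *collapses*.

For a collection $\mathcal O$ of bounded convex domains, let $\mathcal F(\mathcal O)$ consist of all convex domains that are limits of sequences $(\Omega_j-x_j)/r_j$ with $\Omega_j\in\mathcal O$, $x_j\in\mathbb R^n$ and $r_j>0$. This class is closed under translations, dilations and limits.

We write $E(G)=\{e: G+\mathbb Re=G\}$. If $0\in\partial G$, the *tangent cone* at $0$ is $K=\bigcup_{t>0}tG$. The space $E(K)$ is the orthogonal complement of the normal cone at $0$.

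**Lemma 2.2.** *Let $0\in\partial G$, with tangent cone $K$. Let $x_j\to0$, $r_j\to0$ and $(G-x_j)/r_j\to G'$. Then $E(G')\supset E(K)\supset E(G)$. Moreover:*

(i) *If $\operatorname{dist}(x_j,E(G))/r_j$ has a bounded subsequence, then $G'$ is a translate of $K$.*

(ii) *Otherwise $\dim E(G')>\dim E(G)$.*

*Proof.* We may assume $x_j\perp E(G)$. Fix $y\in G'$ and $t\ge0$. For large $j$ the point $p_j=x_j+r_jy$ lies in $G$. If $z\in G$, then also $p_j+tr_j(z-p_j)\in G$, and in the limit $y+tz\in\overline{G'}$. Hence $\overline{G'}+\overline K\subset\overline{G'}$, which gives the inclusions.

Part (i) follows from $G/r_j\to K$. In case (ii) we may assume $x_j/|x_j|\to e$. Then $p_j/|x_j|\to e$, so $e\in\overline K$. Also $(1-tr_j/|x_j|)p_j\in G$ for large $j$, so $y-te\in\overline{G'}$. Thus $e\in E(G')$, while $e\perp E(G)$. ∎

Let $\varepsilon_0\in(0,\frac12]$ be the constant of Proposition 3.1 below.

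**Definition 2.3.** The *corner scale* $\rho(x)=\rho_G(x)$ is the infimum of $\max\{|x-p|,|x-q|\}$ over all $p,q\in\partial G$ that admit outer unit normals $\nu_p,\nu_q$ with $|\nu_p-\nu_q|\ge\varepsilon_0/2$. We allow $p=q$ and put $\inf\emptyset=\infty$.

Clearly $\rho\ge d_G$, the function $\rho$ scales like a length, and it is either $1$-Lipschitz or identically infinite.

**Lemma 2.4.**

(i) *If $G_j\to G$, then $\rho_G(x)\le\liminf_j\rho_{G_j}(x)$ for all $x$.*

(ii) *Let $x\in G$, $r<\rho(x)$ and $B=B(x,r)$. After a rotation, $G\cap B=\{x_n>\varphi(x')\}\cap B$ for a convex function $\varphi$ on $\mathbb R^{n-1}$ with Lipschitz constant at most $\varepsilon_0$.*

*Proof.* Part (i) holds because limits of supporting half-spaces are supporting half-spaces.

For (ii) we may assume that $B$ meets $\partial G$. After a rotation, all outer normals on $\partial G\cap B$ are within $\varepsilon_0/2$ of $-e_n$. The corresponding supporting hyperplanes are graphs of affine functions of slope at most $\varepsilon_0$. Let $\varphi$ be their supremum. Then $G\subset\{x_n>\varphi\}$. If $z\in B\setminus G$, the segment from $x$ to $z$ meets $\partial G$ in $B$, and a supporting hyperplane at that point shows that $z_n\le\varphi(z')$. ∎

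### 2.3 Local solutions

Let $B$ be a ball. A *local solution* on $(G,B)$ with datum $F$ is a function $u\in H^m(B)$ that vanishes outside $G$ and satisfies $Lu=\mathcal DF$ in $G\cap B$. If $F=0$, we call it a *null solution*. We use the following standard facts.

**(S1)** $H_0^m(G)$ consists of the functions in $H^m(\mathbb R^n)$ that vanish outside $G$. Hardy's inequality $\|w/d_G\|\le2\|\nabla w\|$ holds on $H^1_0(G)$ [16].

**(S2)** Let $D$ be a ball of radius $r$ such that $\frac{15}{16}D$ meets $\partial G$, or an annulus with radii $r,2r$ centred on $\partial G$. If $w$ vanishes outside $G$, then it vanishes on a fixed fraction of $D$. Poincaré's inequality gives $\|\nabla^iw\|_D\lesssim r^{j-i}\|\nabla^jw\|_D$ for $i\le j\le m$.

**(S3)** Null solutions satisfy Caccioppoli's inequality: the $H^m$-norm on a smaller concentric ball is bounded by a multiple of the $H^{m-1}(B)$-norm.

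**(S4)** Let $u$ be a local solution and $\chi\in C_c^\infty(B)$. Since $[L,\chi]$ has order $2m-1$,
$$L(\chi u)=\sum_{|\gamma|<m}D^\gamma F_\gamma\quad\text{in }G.$$
Here each $F_\gamma$ is a combination, with coefficients in $C_c^\infty(B)$, of $F$ and of derivatives of $u$ of order at most $m$. Suppose in addition that $B$ has radius $1$ and that $\frac12B$ meets $\partial G$. Then (S2) and the Riesz representation theorem give $L(\chi u)=\mathcal DF'$ in $G$, where $F'$ vanishes outside $B$ and $\|F'\|\lesssim_\chi\|F\|_B+\|\nabla^mu\|_B$.

## 3 Nearly flat convex boundaries

### 3.1 An a priori estimate

For a function $h$ on $\mathbb R^{n-1}$ let
$$[h]^2=\iint\frac{|h(x')-h(y')|^2}{|x'-y'|^{n}}\,dx'\,dy'$$
be its squared $\dot H^{1/2}$-seminorm. Traces on a graph are regarded as functions of $x'$.

**Proposition 3.1.** *There is $\varepsilon_0\in(0,\frac12]$, depending only on $n,m,N,\Lambda$, with the following property. Let $\varphi$ be smooth and convex with $|\nabla\varphi|\le\varepsilon_0$, and let $G=\{x_n>\varphi(x')\}$. Suppose that $u\in C_c^\infty(\overline G)\cap H^m_0(G)$ satisfies $Lu=\mathcal DF$, where $F\in L^2(G)$ has bounded support. Then $\|\nabla^{m+1}u\|\lesssim\|F\|$.*

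*Proof.* Put $X=\|\nabla^{m+1}u\|$, $\psi=\nabla\varphi$ and $\mathbf n=(-\psi,1)$. The implied constants below do not depend on $\varepsilon_0$.

*Step 1.* We claim that
$$X\lesssim\|\nabla'\nabla^mu\|+\|F\|.\tag{3.1}$$
Only $z=\partial_n^{m+1}u$ has to be estimated. For $m=1$ this follows from the equation, because $L(e_n)$ is invertible. Let $m\ge2$ and $|\gamma|=m-1$. If $\gamma_j>0$ for some $j<n$, then $D^\gamma z=D^{\gamma-e_j+e_n}(\partial_j\partial_n^mu)$. Otherwise $D^\gamma z=\partial_n^{2m}u$, and the equation expresses this by derivatives of order $m-1$ of $F$ and of $\nabla'\nabla^mu$. So Lemma A.1(i) gives (3.1).

*Step 2.* Since $\nabla^{m-1}u$ vanishes on $\partial G$, we have there
$$\nabla^mu=\mathbf n^{\otimes m}g,\qquad g=\partial_n^mu|_{\partial G}.$$
Both $g$ and $\psi\otimes g$ are, up to sign, traces of components of $\nabla^mu$. Hence $[g]+[\psi\otimes g]\lesssim X$. We claim that
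$$[\psi^\gamma g]\lesssim\varepsilon_0X\qquad\text{for }2\le|\gamma|\le 2m+1.\tag{3.2}$$
Write $\delta h=h(x')-h(y')$. Then
$$\delta(\psi^\gamma g)=\psi^\gamma(x')\,\delta g+\delta(\psi^\gamma)\,g(y'),\qquad \delta\psi\otimes g(y')=\delta(\psi\otimes g)-\psi(x')\otimes\delta g .$$
As $|\delta(\psi^\gamma)|\lesssim\varepsilon_0|\delta\psi|$, we obtain $|\delta(\psi^\gamma g)|\lesssim\varepsilon_0(|\delta g|+|\delta(\psi\otimes g)|)$. This proves (3.2). No regularity of $\psi$ enters this bound.

*Step 3.* Put $w=\nabla^{m-1}u$ and $\sigma=A\nabla^mu$. Let $\sigma_i\in\mathcal S^{m-1}$ be obtained from $\sigma$ by fixing one index. We have
$$\langle\partial_k\sigma_i,\partial_i\partial_kw\rangle-\langle\partial_i\sigma_i,\partial_k^2w\rangle=\partial_k\langle\sigma_i,\partial_i\partial_kw\rangle-\partial_i\langle\sigma_i,\partial_k^2w\rangle .$$
Sum over $i\le n$ and $k<n$, integrate, and use (2.1). This gives
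$$\Lambda^{-1}\|\nabla'\nabla^mu\|^2\le\operatorname{Re}J+\operatorname{Re}I,\tag{3.3}$$
where
$$J=\int_G\langle\operatorname{div}\sigma,\nabla^{m-1}\Delta'u\rangle,\qquad I=\sum_{i,k}\int_{\mathbb R^{n-1}}\langle\sigma_i,(\mathbf n_i\partial_k-\mathbf n_k\partial_i)\partial_kw\rangle\,dx' .$$

*Step 4.* Let $T_k=\partial_k+\psi_k\partial_n$, which acts on traces as $\partial/\partial x_k$. The vector field in $I$ equals $T_k$ if $i=n$, and $\psi_kT_i-\psi_iT_k$ if $i<n$. On the boundary, $\sigma=A(\mathbf n^{\otimes m}g)$ and $\partial_kw=-\psi_k\mathbf n^{\otimes(m-1)}g$. We expand $I$ in powers of $\psi$. The part of degree one is
$$I_1=-\sum_k\int\langle L(e_n)g,T_k(\psi_kg)\rangle\,dx'.$$
Since $L(e_n)$ is Hermitian, an integration by parts gives
$$\operatorname{Re}I_1=-\frac12\int\Delta\varphi\,\langle L(e_n)g,g\rangle\,dx'\le-\frac1{2\Lambda}\int\Delta\varphi\,|g|^2\,dx' .$$
The rest of $I$ is a finite sum of terms
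$$\int\langle\psi^\alpha Mg,T_j(\psi^\beta g)\rangle=\int\langle M\psi^{\alpha+\beta}g,T_jg\rangle+\int\psi^\alpha T_j(\psi^\beta)\langle Mg,g\rangle,$$
with constant matrices $M$ and $2\le|\alpha|+|\beta|\le2m+1$. By Plancherel's theorem and (3.2), the first integral on the right is $O([\psi^{\alpha+\beta}g][g])=O(\varepsilon_0X^2)$. Convexity gives $|\nabla\psi|\le\Delta\varphi$. So the second integral is $O(\varepsilon_0\int\Delta\varphi\,|g|^2)$, and for small $\varepsilon_0$ it is absorbed by $\operatorname{Re}I_1$. Thus $\operatorname{Re}I\lesssim\varepsilon_0X^2$.

*Step 5.* The equation says that $S=\operatorname{div}\sigma+F$ is orthogonal to $\nabla^{m-1}\phi$ for all $\phi\in C_c^\infty(G)$. If $m=1$, then $S=0$. If $m\ge2$, the trace of $\nabla^{m-2}\Delta'u$ is $|\psi|^2\mathbf n^{\otimes(m-2)}g$, whose seminorm is $O(\varepsilon_0X)$ by (3.2). Lemma A.1(ii) therefore gives
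$$|J|\lesssim\|F\|X+\varepsilon_0\|S\|X\lesssim\|F\|X+\varepsilon_0X^2 .$$
With (3.1) and (3.3) we obtain $X^2\lesssim\varepsilon_0X^2+\|F\|X+\|F\|^2$. The assertion follows for small $\varepsilon_0$. ∎

### 3.2 Localization

**Lemma 3.2.** *Let $G=\{x_n>\varphi(x')\}$, where $\varphi$ is convex with Lipschitz constant at most $\varepsilon_0$. Let $u$ be a local solution on $(G,B)$ with datum $F$, where $B$ has radius $r$. Then*
$$\|\nabla^{m+1}u\|_{G\cap\frac18B}\lesssim\|F\|_B+r^{-1}\|\nabla^mu\|_B .$$

*Proof.* Let $r=1$. If $\partial G$ misses $\frac14B$, we use the interior estimate, after subtracting a polynomial of degree $m-1$. Otherwise choose $\chi\in C_c^\infty(B)$ equal to $1$ on $\frac12B$, and write $L(\chi u)=\mathcal DF'$ as in (S4).

Mollifying $\varphi$ with even kernels gives smooth convex functions $\varphi_j\ge\varphi$ with $|\nabla\varphi_j|\le\varepsilon_0$ that converge uniformly to $\varphi$. Let $G_j\subset G$ be their epigraphs. Choose smooth $F_j\to F'$ in $L^2$, and let $u_j\in H^m_0(G_j\cap B)$ solve $Lu_j=\mathcal DF_j$. Every test function in $G\cap B$ is eventually supported in $G_j\cap B$, so $u_j\to\chi u$ in $H^m$.

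By classical regularity theory [21], $u_j$ is smooth up to $\partial G_j\cap B$. Proposition 3.1 and (S4), applied to $\chi u_j$, give
$$\|\nabla^{m+1}u_j\|_{G_j\cap\frac12B}\lesssim\|F_j\|+\|\nabla^mu_j\|$$
for large $j$. It remains to let $j\to\infty$. ∎

**Corollary 3.3.** *Let $\Omega$ be a bounded convex domain, $u\in H^m_0(\Omega)$ and $Lu=\mathcal DF$. Then*
$$\|\nabla^{m+1}u\|\lesssim\|F\|+\|\rho^{-1}\nabla^mu\| .$$

*Proof.* The function $\rho$ is positive on $\Omega$ and $1$-Lipschitz. Hence $\Omega$ has a Whitney covering by balls $\frac18B$, where $B=B(x,\rho(x)/2)$ and $x\in\Omega$, such that the balls $B$ have bounded overlap. On each $B$ we have $\rho\sim\rho(x)$. Apply Lemmas 2.4(ii) and 3.2, and sum the squares. ∎

## 4 Convex cones

### 4.1 Admissible cones

A *cone* is a convex domain that is invariant under dilations about some point, which we take as the origin. It splits as $K=K_0\times E(K)$, where $K_0\subset E(K)^\perp\cong\mathbb R^k$ contains no line. We write $x=(y,z)$ accordingly. Let $\Sigma=K_0\cap S^{k-1}$, and let $L_0$ be the restriction of $L$ to functions of $y$.

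**Definition 4.1.** The cone $K$ is *admissible* if $k\le1$, or if $L_0v=0$ has no solution in $K_0$ of the form
$$v=|y|^\lambda\omega(y/|y|),\qquad 0\ne\omega\in H^m_0(\Sigma),\qquad m-\tfrac k2<\operatorname{Re}\lambda\le m+1-\tfrac k2 .\tag{4.1}$$

A function of the form (4.1), extended by zero and regarded as independent of $z$, belongs to $H^m_{\rm loc}(\mathbb R^n)$.

**Proposition 4.2.** *Let $K$ be admissible with $k\ge2$, and let $v$ be a null solution on $(K,B)$. Then $|y|^{-1}\nabla^mv\in L^2_{\rm loc}(B)$.*

*Proof. Step 1.* We first work in $\mathbb R^k$. Suppose that $V\in H^m_0(K_0)$ and $f=L_0V=\sum_{|\gamma|<m}D^\gamma F_\gamma$, where the $F_\gamma\in L^2$ vanish for $|y|>R$. We claim that
$$\big\||y|^{-1}\nabla^mV\big\|\lesssim_R\sum_\gamma\|F_\gamma\| .\tag{4.2}$$

Let $\mathcal V_s$ be the completion of $C_c^\infty(K_0)$ in the norm $\||y|^{-s}\nabla^m\cdot\|$. By (S2) on dyadic annuli, this norm is equivalent to $\sum_{j\le m}\||y|^{j-m-s}\nabla^j\cdot\|$. Hence the Mellin transform $\mathcal MV(\lambda)=\int_0^\infty r^{-\lambda-1}V(r\,\cdot)\,dr$ identifies $\mathcal V_s$ with the square integrable $H^m_0(\Sigma)$-valued functions on the line $\operatorname{Re}\lambda=m+s-k/2$. The norm on $H_0^m(\Sigma)$ used here is
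$$\|\omega\|_\lambda^2=\sum_{j\le m}(1+|\lambda|)^{2(m-j)}\|\omega\|^2_{H^j(\Sigma)} .$$
The equation becomes $\mathfrak A(\lambda)\mathcal MV=\mathcal M(|y|^{2m}f)$, where
$$\mathfrak A(\lambda)\omega=|y|^{2m-\lambda}L_0(|y|^\lambda\omega),\qquad\mathfrak A(\lambda):H^m_0(\Sigma)\to H^{-m}(\Sigma).$$

On the line $\operatorname{Re}\lambda=m-k/2$, condition (2.1) and Plancherel's theorem show that $\mathfrak A(\lambda)$ is uniformly coercive for $\|\cdot\|_\lambda$. Moving $\lambda$ to the right by at most $1$ changes $\mathfrak A(\lambda)$ by a compact operator of relative size $O((1+|\lambda|)^{-1})$. So in the closed strip $m-k/2\le\operatorname{Re}\lambda\le m+1-k/2$, the pencil is Fredholm of index zero, and it is uniformly invertible for large $|\operatorname{Im}\lambda|$. By admissibility it is injective throughout this strip. Its inverse is thus holomorphic and uniformly bounded there, from the dual norm to $\|\cdot\|_\lambda$.

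For $0\le s\le1$ and $j<m$ we have $j-m+s\le0$. Therefore $f$ is a bounded functional on $\mathcal V_{-s}$, with norm $\lesssim_R\sum\|F_\gamma\|$. It follows that $\mathcal M(|y|^{2m}f)$ is holomorphic inside the strip and uniformly square integrable, in the dual norm, on its vertical lines. By the Paley–Wiener theorem, $\mathfrak A^{-1}\mathcal M(|y|^{2m}f)$ is the Mellin transform of an element of $\mathcal V_0\cap\mathcal V_1$. The left boundary line identifies this element as $V$, and the right one gives (4.2).

*Step 2.* Difference quotients of $v$ in $z$ are again null solutions. By (S3), all derivatives $D_z^\beta v$ lie in $H^m_{\rm loc}(B)$. Put $V=\chi v$ with $\chi\in C_c^\infty(B)$. Each term of $L-L_0$ contains at most $2m-1$ derivatives in $y$. Together with (S4), this shows that
$$L_0V=\sum_{|\gamma|<m}D_y^\gamma\tilde F_\gamma\quad\text{in }K,$$
where the $\tilde F_\gamma\in L^2$ have bounded support. Applying (4.2) for almost every $z$ and integrating, we get $|y|^{-1}\nabla_y^mV\in L^2$. The other components of $\nabla^mV$ have the form $D_y^\alpha D_z^\beta V$ with $|\alpha|<m$. They lie in $H^1_0(K)$, so Hardy's inequality applies to them, since $d_K\le|y|$. ∎

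**Proposition 4.3.** *Let a cone $K$ be the limit of bounded convex domains $\Omega_j$ on which (2.2) holds with a common constant. Then $K$ is admissible.*

*Proof.* Let $k\ge2$, and suppose that $v$ is a solution of the form (4.1). Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. By (S4), $L(\chi v)=\mathcal DF$ in $K$, with $F$ vanishing outside $B_1$. Let $u_j\in H^m_0(\Omega_j)$ solve $Lu_j=\mathcal DF$. Hardy's inequality gives $\|\nabla^mu_j\|\lesssim\|d_{\Omega_j}F\|\lesssim1$, and (2.2) gives $\|\nabla^{m+1}u_j\|\lesssim1$.

By (S2), a subsequence converges weakly in $H^m_{\rm loc}$ to a function $u$ that vanishes outside $K$. It satisfies $\nabla^mu\in L^2$, $\nabla^{m+1}u\in L^2(K)$ and $Lu=\mathcal DF$ in $K$. Test the equation $L(u-\chi v)=0$ with $\chi(\cdot/R)(u-\chi v)$ and let $R\to\infty$, using (S2) on annuli. This gives $u=\chi v$.

So $\nabla^{m+1}v$ is square integrable in $K$ near $0$. It is also homogeneous in $y\in\mathbb R^k$, of a degree with real part at most $-k/2$. Hence it vanishes. Then $\nabla^{m-1}v$ is affine in $K_0$ and zero on $\partial K_0$, which lies in no hyperplane. Thus $v=0$, a contradiction. ∎

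### 4.2 Wedges

For scalar equations and second order systems, results of the following kind are in [15, Chapter 8]. We give a direct proof for systems of every order.

**Proposition 4.4.** *Every cone with $k=2$ is admissible.*

*Proof.* After a linear change of variables, $K_0$ is the positive quadrant, and the symbol $L_0(\xi)$ is still Hermitian and positive definite. Let $v$ be a solution of the form (4.1). Put
$$w=\lambda-m+1=\alpha+i\beta,\qquad 0<\alpha\le1 .$$

*Step 1.* For $\phi\in C_c^\infty(\mathbb R^2)$, the restriction of $y_1^my_2^m\phi$ to $K_0$ lies in $H^m_0(K_0)$. Hence $y_1^my_2^mL_0v=0$ in the sense of distributions on $\mathbb R^2$. The Laplace transform $\hat v(\zeta)=\int e^{-\zeta\cdot y}v\,dy$ is holomorphic for $\operatorname{Re}\zeta_1,\operatorname{Re}\zeta_2>0$ and homogeneous of degree $-\lambda-2$. It satisfies
$$\partial_{\zeta_1}^m\partial_{\zeta_2}^m\big(L_0(\zeta)\hat v(\zeta)\big)=0 .$$
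The function $U(t)=\hat v(1,t)=t^{-(\lambda+2)/2}\hat v(t^{-1/2},t^{1/2})$ extends holomorphically to the slit plane $\mathbb C\setminus(-\infty,0]$.

Put $P(t)=L_0(1,t)$ and $q=PU$. By homogeneity, the equation above is an Euler equation for $q$, with exponents $j$ and $j-w$ for $0\le j\le m-1$. Therefore
$$q=\begin{cases}a+t^{-w}b,&\deg a,\deg b\le m-1,\quad\text{if }w\ne1,\\ t^{-1}c+p\log t,&\deg c\le m,\ \deg p\le m-2,\quad\text{if }w=1,\end{cases}$$
where $a,b,c,p$ are $\mathbb C^N$-valued polynomials. We must show that $q=0$.

For such polynomials define $R_{ab}(t)=\langle P(t)^{-1}a(t),b(\bar t)\rangle$. This is a rational function without real poles, and $\overline{R_{ab}(\bar t)}=R_{ba}(t)$. On the real axis $R_{aa}\ge0$, and $R_{aa}\equiv0$ only if $a=0$. Also $P(t)^{-1}=O(|t|^{-2m})$ at infinity.

*Step 2.* Let $w=1$. The function $t\langle U(t),p(\bar t)\rangle=R_{cp}+t\log t\,R_{pp}$ is holomorphic in the slit plane, bounded at $0$, and $O(|t|^{-2})$ at infinity. Integration around the slit gives $\int_{-\infty}^0tR_{pp}\,dt=0$, so $p=0$. Then $tU=P^{-1}c$ is entire and tends to zero at infinity. Hence $q=0$.

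*Step 3.* Let $w\ne1$. The function
$$t^\alpha\langle U(t),a(\bar t)\rangle-t^{i\beta}\langle U(t),b(\bar t)\rangle=t^\alpha R_{aa}-t^{-\alpha}R_{bb}+t^{-i\beta}R_{ba}-t^{i\beta}R_{ab}$$
is holomorphic in the slit plane. The reflection $h(t)\mapsto\overline{h(\bar t)}$ fixes the first two terms on the right and changes the sign of the remaining part. Consequently
$$H=t^\alpha R_{aa}-t^{-\alpha}R_{bb}$$
is holomorphic in the slit plane too. If $\alpha<1$, integration of $H$ around the slit gives
$$\sin(\pi\alpha)\int_{-\infty}^0\big(|t|^\alpha R_{aa}+|t|^{-\alpha}R_{bb}\big)\,dt=0,$$
and so $a=b=0$.

*Step 4.* Let $\alpha=1$ and $\beta\ne0$. Now $tH=t^2R_{aa}-R_{bb}$ is entire and bounded, hence constant. Its value at $0$ is $-R_{bb}(0)\le0$. Its limit at infinity is $\langle L_0(0,1)^{-1}a_{m-1},a_{m-1}\rangle\ge0$, where $a_{m-1}$ is the coefficient of $t^{m-1}$ in $a$. Both numbers therefore vanish. So $b=tb'$ and $q=a+t^{-i\beta}b'$, with $\deg a,\deg b'\le m-2$.

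The function $\langle U(t),a(\bar t)\rangle=R_{aa}+t^{-i\beta}R_{b'a}$ has integral zero along both $\mathbb R+i0$ and $\mathbb R-i0$. Since $\beta\ne0$, subtracting these two relations gives $\int_{-\infty}^0|t|^{-i\beta}R_{b'a}=0$. Hence
$$\int_{\mathbb R}R_{aa}+\int_0^\infty t^{-i\beta}R_{b'a}=0 .$$
In the same way, $t^{i\beta}\langle U(t),b'(\bar t)\rangle$ yields $\int_{\mathbb R}R_{b'b'}+\int_0^\infty t^{i\beta}R_{ab'}=0$. The sum of the two identities is
$$\int_0^\infty\langle P^{-1}q,q\rangle\,dt+\int_{-\infty}^0(R_{aa}+R_{b'b'})\,dt=0 .$$
Thus $q=0$. ∎

## 5 Decay of the energy near corners

The set $\{\rho\le\theta\}$ consists of the points from which a corner is visible at scale $\theta$. We now show that it carries little energy.

**Definition 5.1.** A convex domain $G$ is *tame* if for every ball $B$, every null solution $v$ on $(G,B)$ and every compact $Q\subset B$,
$$\int_{Q\cap\{\rho\le\theta\}}|\nabla^mv|^2=o(\theta^2)\qquad\text{as }\theta\to0 .$$
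A class $\mathcal G$ of convex domains is *hereditary* if $G\in\mathcal G$ and $B(x,2r)\subset B_2$ imply $(G-x)/r\in\mathcal G$.

### 5.1 A compactness argument

**Lemma 5.2.** *Let $\mathcal G_1\supset\mathcal G_2\supset\cdots$ be hereditary classes. Assume that every convex domain that is a subsequential limit of domains $G_j\in\mathcal G_j$ is tame. Then there are $j$, $c$ and $\delta>0$ such that*
$$\int_{B_1\cap\{\rho\le\theta\}}|\nabla^mv|^2\le c\,\theta^{2+\delta}\int_{B_2}|\nabla^mv|^2\tag{5.1}$$
*for all $G\in\mathcal G_j$, all null solutions $v$ on $(G,B_2)$ and all $0<\theta\le1$.*

*Proof. Step 1.* Put $\eta=5^{-n}/2$. We claim that there is $j\ge8$ with the following property: for each $G\in\mathcal G_j$ and each null solution $v$ on $(G,B_2)$, some $\tau\in\{\frac18,\frac19,\dots,\frac1j\}$ satisfies
$$\int_{B_{3/2}\cap\{\rho\le3\tau\}}|\nabla^mv|^2\le\eta\,\tau^2\int_{B_2}|\nabla^mv|^2 .\tag{5.2}$$
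Otherwise there are $G_j\in\mathcal G_j$ and $v_j$ with $\|\nabla^mv_j\|_{B_2}=1$ that violate (5.2) for all these $\tau$. Taking $\tau=\frac18$ shows that $\partial G_j$ meets $B_{15/8}$. By (S2), the sequence $v_j$ is bounded in $H^m(B_2)$.

Along a subsequence, $v_j\to v$ weakly in $H^m$ and strongly in $H^{m-1}$, and $G_j$ either collapses or converges to a tame domain $G$. In the first case $v=0$. In the second case $v$ is a null solution on $(G,B_2)$.

Let $0\le\chi\in C_c^\infty(B_2)$ equal $1$ on $B_{3/2}$. In both cases $a(v_j,\chi v_j)=0=a(v,\chi v)$. The terms in which a derivative falls on $\chi$ converge. Hence
$$\int\chi\langle A\nabla^mv_j,\nabla^mv_j\rangle\to\int\chi\langle A\nabla^mv,\nabla^mv\rangle,$$
and $\nabla^mv_j\to\nabla^mv$ strongly in $L^2(B_{3/2})$. This excludes $v=0$. Lemma 2.4(i) and Fatou's lemma now give
$$\int_{B_{3/2}\cap\{\rho_G\le3\tau\}}|\nabla^mv|^2\ge\eta\tau^2\qquad\text{for }\tau=\tfrac18,\tfrac19,\dots$$
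This contradicts the tameness of $G$.

*Step 2.* Fix this $j$. Let $\Phi(\theta)\le\theta^{-2}$ be the least constant such that the left side of (5.1) is at most $\theta^2\Phi(\theta)\int_{B_2}|\nabla^mv|^2$ for all $G\in\mathcal G_j$ and all $v$.

Let $\theta\le1/j$. Given $G$ and $v$, choose $\tau$ as in (5.2), and take a maximal $\tau$-separated subset $\{x_l\}$ of $B_1\cap\{\rho\le\theta\}$. The balls $B(x_l,\tau)$ cover this set. Their doubles lie in $B_{3/2}\cap\{\rho\le3\tau\}$ and overlap at most $5^n$ times. Since $\mathcal G_j$ is hereditary,
$$\int_{B(x_l,\tau)\cap\{\rho\le\theta\}}|\nabla^mv|^2\le(\theta/\tau)^2\,\Phi(\theta/\tau)\int_{B(x_l,2\tau)}|\nabla^mv|^2 .$$
Summing over $l$ and using (5.2), we obtain
$$\Phi(\theta)\le\tfrac12\max_{8\le i\le j}\Phi(i\theta),\qquad\theta\le1/j .$$
Define $\delta$ by $j^\delta=2$. The bound $\Phi(\theta)\le2j^2\theta^\delta$ holds on $[1/j,1]$, and the recursion extends it to $(0,1]$. ∎

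### 5.2 Dimension reduction

**Proposition 5.3.** *Let $\mathcal F$ be a class of convex domains that is closed under translations, dilations and limits. If all cones in $\mathcal F$ are admissible, then all members of $\mathcal F$ are tame.*

*Proof.* We use downward induction on $e=\dim E(G)$. If $e=n$, then $G=\mathbb R^n$ and $\rho\equiv\infty$. Let $e<n$, and assume the assertion for all larger values.

*Step 1.* Let $K\in\mathcal F$ be a cone with $\dim E(K)=e$. If $k=1$, then $\rho\equiv\infty$ again. For $k\ge2$ consider the hereditary classes
$$\mathcal G_j=\{(K-x)/r:\ \operatorname{dist}(B(x,2r),E(K))\ge jr\}.$$
By the invariances of $K$, the centres and radii in any sequence from these classes may be taken to tend to zero. So Lemma 2.2(ii) and the induction hypothesis show that all limits are tame. By Lemma 5.2, the rescaled form of (5.1) holds on every ball with centre $(y,z)$ and radius $\kappa|y|$, provided $\kappa$ is small.

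Let $v$ be a null solution on $(K,B)$ and let $Q\subset B$ be compact. Decreasing $\kappa$, we cover $Q\setminus E(K)$ by such balls, so that their doubles have bounded overlap and lie in a compact set $Q'\subset B$. We use (5.1) on the balls of radius at least $\theta$, and the trivial bound on the others. This gives
$$\theta^{-2}\int_{Q\cap\{\rho\le\theta\}}|\nabla^mv|^2\lesssim\int_{Q'}\min\{1,(\theta/|y|)^\delta\}\,\frac{|\nabla^mv|^2}{|y|^2}.$$
By Proposition 4.2 and dominated convergence, the right side tends to zero. So $K$ is tame.

*Step 2.* Let $G\in\mathcal F$ be arbitrary with $\dim E(G)=e$. Tameness is a local property, and $\rho$ is positive off $\partial G$. It therefore suffices to work near a point $x_0\in\partial G$. Put
$$\mathcal G_j=\{(G-x)/r:\ B(x,2r)\subset B(x_0,1/j)\}.$$
All limits belong to $\mathcal F$. By Lemma 2.2, each of them either has $\dim E>e$ or is a cone with $\dim E=e$. So each is tame, by the induction hypothesis or by Step 1. Lemma 5.2 now gives the required decay on small balls centred at $x_0$. ∎

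## 6 The Dirichlet problem in $H^{m+1}(\Omega)$

We can now state and prove the results announced in the introduction. A *vertex* of a convex domain in $\mathbb R^3$ is a boundary point whose normal cone has dimension three.

**Theorem 6.1.** *Let $L$ be as in Section 2.1.*

(i) Criterion. *Let $\mathcal O$ be any collection of bounded convex domains in $\mathbb R^n$. Estimate (2.2) holds with one constant for all $\Omega\in\mathcal O$ if and only if every cone in $\mathcal F(\mathcal O)$ is admissible.*

(ii) The plane. *If $n=2$, then (2.2) holds on every bounded convex domain, with a constant that depends only on $L$.*

(iii) Edges. *In every dimension, (2.2) holds on each bounded convex domain whose normal cones all have dimension at most two.*

(iv) Three dimensions. *If $n=3$, then (2.2) holds on a bounded convex domain if and only if the tangent cone at each of its vertices is admissible.*

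**Remark 6.2.**

(i) By Remark 2.1, part (ii) covers every self-adjoint strongly elliptic system in the plane that is homogeneous of order $2m$ with constant coefficients. Examples are anisotropic plane elasticity and anisotropic plates. Applied to the stream function, it gives $\|\nabla^2\mathbf v\|+\|\nabla p\|\le c\|\mathbf f\|$ for the no-slip Stokes problem on all bounded convex plane domains, with an absolute constant.

(ii) Self-adjointness matters. For non-self-adjoint second order operators with complex coefficients, the gradient can be unbounded at a convex corner [15, 19].

(iii) Every cone $K$ is a tangent cone of $K\cap B_1$. So if $L$ has full regularity on each bounded convex domain in $\mathbb R^n$, part (i) shows that the constant can be chosen independent of the domain.

(iv) We do not determine which cones with $k\ge3$ are admissible for a given operator. For $n\ge3$ we also do not treat operators with a positive symbol that have no representation satisfying (2.1).

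*Proof of Theorem 6.1(i).* Necessity follows from Proposition 4.3 and the invariance of (2.2).

Conversely, assume that all cones in $\mathcal F=\mathcal F(\mathcal O)$ are admissible. By Proposition 5.3 we may apply Lemma 5.2 with $\mathcal G_j=\mathcal F$ for all $j$. Hence (5.1) holds on all of $\mathcal F$. The constants below depend only on $L$ and on the constants in (5.1).

Let $\Omega\in\mathcal O$, $u\in H^m_0(\Omega)$ and $Lu=\mathcal DF$, with $F$ extended by zero. Put
$$D(r)=r^{-2}\int_{\{\rho\le r\}}|\nabla^mu|^2 .$$
Fix $r>0$ and $\theta\in(0,1]$. Let $\{x_l\}$ be a maximal $r$-separated subset of $\{\rho\le\theta r\}$, and put $B_l=B(x_l,r)$. The balls $2B_l$ lie in $\{\rho\le3r\}$ and overlap at most $5^n$ times.

Let $z_l\in H^m_0(\Omega\cap2B_l)$ solve $Lz_l=\mathcal DF$. Hardy's inequality in $\Omega$ gives
$$\Lambda^{-1}\|\nabla^mz_l\|^2\le\|d_\Omega F\|_{2B_l}\,\|d_\Omega^{-1}\nabla^{m-1}z_l\|\le2\|\rho F\|_{2B_l}\|\nabla^mz_l\| .$$
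The function $u-z_l$ is a null solution on $(\Omega,2B_l)$. So (5.1) yields
$$\int_{B_l\cap\{\rho\le\theta r\}}|\nabla^mu|^2\lesssim\theta^{2+\delta}\int_{2B_l}|\nabla^mu|^2+\int_{2B_l}\rho^2|F|^2 .$$
Summing over $l$, we find
$$D(\theta r)\le c_1\theta^\delta D(3r)+c_1\theta^{-2}r^{-2}\int_{\{\rho\le3r\}}\rho^2|F|^2 .$$
Fix $\theta$ with $c_1\theta^\delta\le\frac12$, and integrate over $(s,\infty)$ against $dr/r$. By Fubini's theorem,
$$\int_{\theta s}^\infty D(r)\frac{dr}r\le\frac12\int_{3s}^\infty D(r)\frac{dr}r+c_2\|F\|^2 .$$
The integrals are finite, because $D(r)\le r^{-2}\|\nabla^mu\|^2$. We absorb the first term on the right and let $s\to0$. This gives
$$\|\rho^{-1}\nabla^mu\|^2=2\int_0^\infty D(r)\frac{dr}r\le4c_2\|F\|^2 .$$
Corollary 3.3 completes the proof. ∎

*Proof of Theorem 6.1(ii)–(iv).* By Proposition 4.4, every cone with $k\le2$ is admissible. Part (ii) thus follows from part (i), with $\mathcal O$ the collection of all bounded convex plane domains.

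Now let $\mathcal O=\{\Omega\}$, and let a cone $K'\ne\mathbb R^n$ be the limit of $(\Omega-x_j)/r_j$. Since $K'$ is unbounded and $\Omega$ is bounded, $r_j\to0$. Along a subsequence, $x_j$ converges to a point $x_0\in\partial\Omega$. By Lemma 2.2, the number $k$ for $K'$ is at most the dimension of the normal cone at $x_0$. This proves (iii).

If $n=3$ and $K'$ has $k=3$, the same lemma shows that $x_0$ is a vertex and that $K'$ is a translate of its tangent cone. Conversely, all tangent cones of $\Omega$ belong to $\mathcal F(\{\Omega\})$. This proves (iv). ∎

As in Kadlec's theorem, the coefficients may be Lipschitz functions.

**Corollary 6.3.** *Let $\Omega$ be a bounded convex domain whose normal cones have dimension at most two, for example any bounded convex plane domain. Let $A(x)$ be Lipschitz on $\overline\Omega$ and satisfy (2.1) at every point. Then*
$$L=(\nabla^m)^*A(x)\nabla^m:\ H^{m+1}(\Omega)\cap H^m_0(\Omega)\to H^{1-m}(\Omega)$$
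*is an isomorphism.*

*Proof.* For constant $A$ this is Theorem 6.1(iii). The set of constant $A$ satisfying (2.1) is compact, so their inverses are uniformly bounded. Let $L_{x_0}$ have the coefficient $A(x_0)$. If $u$ vanishes outside $B(x_0,r)$, then
$$\|(L-L_{x_0})u\|_{H^{1-m}}\lesssim r\|u\|_{H^{m+1}}+\|u\|_{H^m}.$$
A fine partition of unity and the energy estimate therefore give
$$\|u\|_{H^{m+1}}\lesssim\|Lu\|_{H^{1-m}}+\|u\|_{H^m}\lesssim\|Lu\|_{H^{1-m}}$$
for all $u\in H^{m+1}\cap H^m_0$. This estimate is uniform along the family $(1-t)I+tA(x)$, $0\le t\le1$. The method of continuity finishes the proof. ∎

## A Two consequences of Calderón's formula

Part (i) of the next lemma is a form of Nečas's inequality [20]. We prove both parts from Calderón's representation formula [4], in order to see that the constants do not depend on the graph.

**Lemma A.1.** *Let $G$ be the epigraph of a smooth function with Lipschitz constant at most $\frac12$. Let $k\ge1$ and $z\in C_c^\infty(\overline G)$.*

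(i) *Suppose that $D^\gamma z=\sum_{|\beta|=k}D^\beta F_{\gamma\beta}$ in $G$ for all $|\gamma|=k$, where the $F_{\gamma\beta}\in L^2(G)$ have bounded support. Then $\|z\|\lesssim\sum\|F_{\gamma\beta}\|$.*

(ii) *Suppose that $S\in L^2(G;\mathcal S^k)$ has bounded support and is orthogonal to $\nabla^k\phi$ for all $\phi\in C_c^\infty(G)$. Then*
$$\Big|\int_G\langle S,\nabla^kz\rangle\Big|\lesssim\|S\|\,[\nabla^{k-1}z].$$

*Proof.* Let $\Gamma=\{x_n>|x'|\}$. Choose $\omega\in C_c^\infty(\Gamma\cap S^{n-1})$ with integral one. For $l\ge1$ put
$$\mathcal K(x)=\frac{\omega(x/|x|)}{(l-1)!}\,\frac{x^{\otimes l}}{|x|^n},\qquad TY=\sum_I\mathcal K_I*Y_I\quad\text{for }Y\in C_c^\infty(\mathbb R^n;\mathcal S^l),$$
where $I$ runs over $l$-tuples of indices. Taylor's formula along rays gives $T\nabla^l\phi=\phi$ for $\phi\in C_c^\infty(\mathbb R^n)$. Since $G+\overline\Gamma\subset G$, convolution with $\mathcal K$ maps $C_c^\infty(G)$ to smooth functions supported in $G$. The distribution $\nabla^l\mathcal K$ is homogeneous of degree $-n$ and smooth off the origin, so its Fourier transform is bounded.

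For (i), take $l=k$ and $\phi\in C_c^\infty(G)$. Then $\phi=\sum_I\partial_I(\mathcal K_I*\phi)$ and $\|\nabla^k(\mathcal K_I*\phi)\|\lesssim\|\phi\|$. Integrating by parts, we get $|\int\langle z,\phi\rangle|\lesssim\|\phi\|\sum\|F_{\gamma\beta}\|$. The bounded supports allow us to cut off $\mathcal K_I*\phi$ far away.

For (ii), take $l=k-1$ and $Z=\nabla^{l}z$. The trace theorem for the half-space [3], transferred to $G$ by a vertical shear, states that
$$[Z]\sim\inf\{\|\nabla(Z-Y)\|_G:\ Y\in C_c^\infty(G;\mathcal S^l)\}.$$
It therefore suffices to find, for each such $Y$, a smooth function $\phi$ supported in $G$ with
$$\|\nabla^k(z-\phi)\|_G\lesssim\|\nabla(Z-Y)\|_G,$$
because $S$ is orthogonal to $\nabla^k\phi$. If $l=0$, take $\phi=Y$.

If $l\ge1$, take $\phi=TY$. The operator $\nabla^lT$ is a Fourier multiplier with a bounded symbol $\Pi(\xi)$, which fixes all tensors $\xi^{\otimes l}g$. These are exactly the symmetric tensors $W$ for which $\xi\wedge W=(\xi_iW_{jI'}-\xi_jW_{iI'})$ vanishes. Hence $|\xi|\,|W-\Pi(\xi)W|\lesssim|\xi\wedge W|$. By Plancherel's theorem,
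$$\|\nabla Y-\nabla^k\phi\|\lesssim\|\operatorname{curl}Y\|=\|\operatorname{curl}(Y-Z)\|_G\lesssim\|\nabla(Z-Y)\|_G .$$
The triangle inequality gives the required bound. ∎
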